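\documentclass[10pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Pv}{\mathbb{P}}
\newcommand{\Ev}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\FB}{\mathrm{FB}}
\newcommand{\Esc}{\mathrm{Esc}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\gap}{\mathrm{gap}}

\begin{document}

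\title[Discontinuity in jamming percolation]{Discontinuity and sharpness in planar jamming percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study jamming percolation on $\Z^2$. Sites are initially empty with probability $q$, independently, and particles that lack local support are then removed until none such is left. Physicists predict that, for a wide range of removal rules, the density of the remaining particles jumps at the critical point, while the crossover length diverges faster than any power law. Proofs are known for the spiral model and some of its relatives, and they rely on the fact that the critical point of these models is that of oriented percolation.

We prove the prediction for every monotone rule that is invariant under quarter turns, has a non-trivial critical point, and satisfies a local planarity condition. No information on the value of the critical point is used. For the same rules we show that the transition is sharp, and that the relaxation time of the associated kinetically constrained model diverges faster than any power law. As a corollary, the force-balance rule of Schwarz, Liu and Chayes has a discontinuous transition at every range $L\ge2$.

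The knights model, and the force-balance rule combined with a $3$-core constraint, are not planar, and for them discontinuity remains open. We do show that they have no macroscopic holes at criticality.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}
How many grains can be taken out of a packing before it collapses? When it does collapse, does its rigid part thin out gradually, or does it vanish all at once? Simple lattice models for these questions are provided by \emph{bootstrap percolation}: place particles at random, and keep removing those that are not supported by their neighbors. In the original model \cite{CLR79} a particle needs $k$ occupied neighbors, and what remains is the \emph{$k$-core}. On regular trees, the density of the $k$-core with $k\ge3$ jumps at the critical point. On $\Z^d$, on the other hand, either finite clusters of particles support themselves, or an arbitrarily small density of vacancies empties the whole lattice \cite{Ent87,Sch92}.

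Toninelli, Biroli and Fisher \cite{TBF06} proposed that a jump can be restored in two dimensions by making the support depend on the \emph{directions} of the neighbors. They called the resulting transition \emph{jamming percolation}, and predicted two features for it: the final density is discontinuous, and finite-size effects persist up to a length that diverges faster than any power law. The argument for their first example, the knights model, turned out to be incomplete \cite{JS07}. For a second example, the spiral model, Toninelli and Biroli \cite{TB08} proved both features, assuming crossing estimates for critical oriented percolation. Estimates of this type were later established in \cite{DTT18}, and some relatives of the spiral model are treated in \cite{JS08}. In all these works, the starting point is that the critical point \emph{equals} that of oriented percolation, so that a frozen structure can be assembled from oriented paths.

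A more mechanical rule was introduced by Schwarz, Liu and Chayes \cite{SLC06}. In \emph{force-balance percolation}, a particle needs a neighbor above it, one below it, one to its left and one to its right. They combine this rule with a $3$-core constraint. Jeng and Schwarz \cite{JS10} showed that the critical point is non-trivial, and their simulations indicate a jamming transition. They also point out the obstacle to a proof, namely that the critical point cannot be identified, and they ask how generic this type of transition is.

In the mathematical literature, these models belong to the \emph{subcritical} class of $\CU$-bootstrap percolation \cite{BBPS16,BSU15}. Little is known about the nature of the transition in this class. Hartarsky \cite{Har21} proved exponential decay above a second, possibly larger, critical point $\tilde q_c$, and conjectured that the two critical points agree.

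\subsection{Our contribution}
In this paper we establish the jamming scenario for a class of rules whose critical point is not known. The class is defined by invariance under quarter turns and by a \emph{planarity} condition, which can be verified by inspecting finitely many pairs of segments. It contains the force-balance rule of every range $L\ge2$, as well as the spiral model.

For all rules in this class, a positive fraction of the particles stays frozen at the critical point, see Theorem \ref{thm:disc}. Beyond the critical point, the probability that a particle survives in a box decays exponentially, see Theorem \ref{thm:sharp}. This confirms the conjecture of \cite{Har21} for these rules. Nevertheless, just beyond the critical point, the frozen phase persists in all boxes of polynomial size, see Theorem \ref{thm:length} and Corollary \ref{cor:kcm}.

Planarity is used in only one half of the proof. The other half applies to all symmetric rules, and shows that at criticality all holes are of vanishing size compared to the box, see Theorem \ref{thm:general}. This is as far as we get for the knights model and for the force-balance rule \emph{with} the $3$-core constraint.

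\emph{New techniques.} We never construct a frozen structure. Instead, we ask whether an empty square of radius $r$ is able to open a hole ten times its size. If this has probability at least $\eta$ for arbitrarily large $r$, then the boundary of a large hole can be tilted outwards on each of these scales, by an amount that depends on $\eta$ but \emph{not on the scale}. The gains add up, and finitely many scales suffice to make large holes grow forever. This is an open condition in $q$, so it must fail at the critical point. Critical holes are therefore confined on all large scales, and a boxing argument turns confinement into a positive frozen density.

Several ingredients have well-known predecessors. Adding up a fixed contribution from each scale is in the spirit of Aizenman and Burchard \cite{AB99}. Excluding a behavior at criticality because it is an open condition is the strategy of \cite{Dur84,BG90}. Growing droplets go back to \cite{Ent87}, and isolating a single bad box is standard in multiscale analysis \cite{FS83}. The role of crossing properties in the spiral model was recognized in \cite{JS08,TB08}.

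\emph{Notation.} We write $|x|$ for the supremum norm, and measure distances and diameters in this norm. We put $B_n:=[-n,n]^2$. When a subset of the plane is used as a set of sites, we mean the sites that it contains. Constants $c,C\in(0,\infty)$ may change from line to line. An event is increasing if it is preserved when more sites are made empty. By the Harris inequality, increasing events are positively correlated.

\subsection{The model and results}\label{s:results}
An \emph{update family} $\CU$ is a finite collection of finite non-empty subsets of $\Z^2\setminus\{0\}$, called \emph{rules}. Starting from a set $A$ of empty sites, in each time step we empty every site $x$ for which $x+X$ is entirely empty for some $X\in\CU$. We call a set of sites $I$ \emph{closed} if $x+X\subseteq I$ with $X\in\CU$ implies $x\in I$. The set $[A]$ of sites that are eventually empty is the smallest closed set containing $A$.

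Under $\Pv_q$, each site belongs to $A$ with probability $q$, independently. We define
\[
\theta_n(q):=\Pv_q\big(0\notin[A\cap B_n]\big),\qquad
\theta(q):=\Pv_q\big(0\notin[A]\big)=\lim_{n\to\infty}\theta_n(q),
\]
and $q_c:=\sup\{q:\theta(q)>0\}$. Both functions are non-increasing in $q$.

\begin{definition}[Jamming family]
An update family is a \emph{jamming family} if it is invariant under the rotation by $\pi/2$, some rule lies in an open half-plane whose boundary passes through the origin, and $q_c>0$.
\end{definition}

The second condition implies that $q_c<1$, since every site outside $[A]$ starts an infinite self-avoiding occupied path with steps in that rule. When it fails, $q_c=1$ by \cite{BBPS16}. Thus, jamming families are precisely the symmetric families with $0<q_c<1$.

A \emph{bond} is a closed straight segment $[u,v]$ between two sites such that $v-u$ belongs to some rule. Different bonds may cross each other.

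\begin{definition}[Planarity]\label{def:planar}
A jamming family is \emph{planar} if for every $X\in\CU$, every $b\in X$ and every bond $[u,v]$ that meets the half-open segment $(0,b]$, at least one of the following holds:
\begin{enumerate}
\item[(i)] $\{u,v\}$ meets $X\cup\{0\}$;
\item[(ii)] $\{u,v\}$ meets $b+Y$ for every $Y\in\CU$.
\end{enumerate}
\end{definition}

In words, if a bond between two particles separates $0$ from $b$, then these particles either block the rule $X$ at the origin, or they keep $b$ in place. Our main result is the following.

\begin{theorem}[Discontinuity]\label{thm:disc}
Every planar jamming family satisfies $\theta(q_c)>0$. Moreover, $\theta_n(q_c)-\theta(q_c)=O(n^{-a})$ for every $a>0$.
\end{theorem}

The next two theorems describe the other side of the critical point.

\begin{theorem}[Sharpness]\label{thm:sharp}
For every planar jamming family and every $q\in(q_c,1)$, there is a $c>0$ such that $\theta_n(q)\le\e^{-cn}$ for all $n$.
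\end{theorem}

\begin{theorem}[Crossover length]\label{thm:length}
For every planar jamming family and every $a>0$,
\[
\lim_{q\downarrow q_c}\theta_{(q-q_c)^{-a}}(q)=\theta(q_c).
\]
In particular, $\Xi(q):=\min\{n:\theta_n(q)\le\theta(q_c)/2\}$ diverges faster than any power of $1/(q-q_c)$.
\end{theorem}

In the \emph{kinetically constrained model} with family $\CU$, the state of a site $x$ is resampled at rate one whenever $x+X$ is empty for some rule $X$, see \cite{CMRT08}. Write $\chi_x$ for the indicator of this constraint, and $\Var_x$ for the variance with respect to the state of $x$. The inverse of the relaxation time is
\begin{equation}\label{eq:gap}
\gap(q):=\inf_f\frac{\sum_x\Ev_q[\chi_x\Var_x(f)]}{\Var(f)},
\end{equation}
where $f$ ranges over the non-constant functions of finitely many sites.

\begin{corollary}[Relaxation time]\label{cor:kcm}
For every planar jamming family, $\gap(q)>0$ for $q\in(q_c,1)$, while $\gap(q)=O((q-q_c)^a)$ as $q\downarrow q_c$, for every $a>0$.
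\end{corollary}

The \emph{force-balance family} $\FB_L$ of range $L$ consists of the rule
\[
X^{\uparrow}:=\{y\in\Z^2:|y|\le L,\ y_2>0\}
\]
and its three rotations. A particle stays precisely when it has a neighbor within distance $L$ in each of the four open coordinate half-planes around it. The rule in \cite{SLC06,JS10} has $L=2$.

\begin{corollary}[Force-balance percolation]\label{cor:fb}
For every $L\ge2$, $\FB_L$ is a planar jamming family. Its transition is therefore discontinuous and sharp, and its crossover length and relaxation time diverge faster than any power law.
\end{corollary}

For families with rules in $B_1$, the only bond that meets $(0,b]$ without ending in $b$ is the diagonal that crosses a diagonal $b$. Such a jamming family is hence planar as soon as each rule that contains a corner of $B_1$ also contains a nearest neighbor of that corner. This covers the spiral model, whose rules are the rotations of $\{(0,1),(1,1),(1,0),(1,-1)\}$.

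Finally, we drop planarity. For a set $I$ of empty sites, a \emph{wall} of $I$ is a bond with both endpoints outside $I$. We write $W(I)$ for the union of the walls, and call the connected components of $\R^2\setminus W(I)$ the \emph{cells} of $I$.

\begin{theorem}[No macroscopic holes]\label{thm:general}
For every jamming family and every $\ve>0$,
\[
\lim_{n\to\infty}\Pv_{q_c}\big(\text{some cell of }[A\cap B_n]\text{ meets }B_n\text{ and has diameter at least }\ve n\big)=0.
\]
In particular, $\Pv_{q_c}(B_{\ve n}\subseteq[A\cap B_n])\to0$.
\end{theorem}

This differs from critical Bernoulli percolation in the plane, where vacant clusters comparable to the box occur with probability bounded away from zero.

\subsection{Organization of the paper}
Section \ref{s:discussion} explains what our method leaves open. Section \ref{s:walls} contains the deterministic geometry of cells, and verifies that $\FB_L$ is planar. In Section \ref{s:escape} we show that holes which escape on infinitely many scales empty the lattice. This is the core of the paper. In Section \ref{s:boxing} we show that otherwise the dynamics is local. We combine the two in Section \ref{s:critical}, where we prove Theorems \ref{thm:disc} and \ref{thm:general}, and in Section \ref{s:off}, where we prove the results for $q>q_c$.

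\subsection{Discussion and open problems}\label{s:discussion}
Some symmetry is needed for Theorem \ref{thm:disc}. The family with the two rules $\pm\{(1,1),(-1,1)\}$ is invariant under half turns only. Its frozen sites lie on bi-infinite oriented paths, so that $\theta(q_c)=0$ by \cite{BG90}.

The main limitation of our method is planarity. Adding the $3$-core constraint to $\FB_2$ adds, among others, the rule $X=B_2\setminus\{0,(1,1),(-1,-1)\}$. Definition \ref{def:planar} then fails for $b=(2,2)$ and the bond from $(1,1)$ to $(-1,3)$. In this model, and in the knights model, a sequence of removals can pass through a wall and leave the wall standing. Theorem \ref{thm:general} shows that a long sequence has to do so many times, but we cannot exclude that it does. The following prediction of \cite{TBF06,SLC06,JS10} is therefore not settled here.

\begin{conjecture}
The knights model, and $\FB_2$ with the $3$-core constraint, satisfy $\theta(q_c)>0$.
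\end{conjecture}

Our bounds are also not quantitative. For the spiral model, $\log\Xi(q)$ is predicted to grow as a power of $1/(q-q_c)$, see \cite{TBF06,TB08}, and the simulations in \cite{JS10} suggest the same for force balance.

\begin{conjecture}
For every planar jamming family there is a $c>0$ such that $\Xi(q)\ge\exp\{(q-q_c)^{-c}\}$ for all $q>q_c$ close to $q_c$.
\end{conjecture}

Three-dimensional force-balance percolation \cite{JS10} needs a new idea, since there a path of particles can go around a path of empty sites.

\section{Walls and cells}\label{s:walls}
In this section we collect the deterministic properties of cells. From now on, $\CU$ is a fixed jamming family.

We start by choosing coordinates. Since lying in an open half-plane is an open condition, there are a rule $X$ and a vector $w\in\Z^2$ with $\langle y,w\rangle>0$ for all $y\in X$. We rotate and rescale the plane so that $w$ becomes $e_1$. The sites then form a lattice $\LL\supseteq\Z^2$, and the model is invariant under translations by $\Z^2$ and under quarter turns. In the new coordinates, there are $\beta>0$ and an integer $\ell\ge\beta$ such that
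\begin{equation}\label{eq:coords}
\text{all rules lie in }[-\ell,\ell]^2,\text{ and each of the four sets }\{\pm y_i\ge\beta\}\text{ contains a rule.}
\end{equation}
We use these coordinates in the rest of the paper, and write $Q_r(z):=z+[-r,r]^2$ and $Q_r:=Q_r(0)$. The original boxes satisfy $Q_{n/C}\subseteq B_n\subseteq Q_{Cn}$.

Cells are open and path-connected. We shall use three simple facts without further mention:
\begin{itemize}
\item If $I\subseteq I'$, then every cell of $I$ is contained in a cell of $I'$.
\item If all sites within distance $\ell$ of a point belong to $I$, then this point is not in $W(I)$.
\item If $I$ is closed, then every site outside $I$ is an endpoint of a wall. Hence all sites in a cell of $I$ belong to $I$.
\end{itemize}
The first lemma is a convexity property of cells.

\begin{lemma}[Four quadrants]\label{lem:quadrants}
Let $\Omega$ be a cell of a closed set $I$. If $\Omega$ meets each of the four open coordinate quadrants around a point $z$, then $z\notin W(I)$.
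\end{lemma}

\begin{proof}
Suppose that $z\in W(I)$. Take a path in $\Omega$ that visits all four quadrants. It avoids $z$, so its angle around $z$ has a continuous determination. The range of this angle is an interval that meets all four open quadrants, and hence contains three consecutive multiples of $\pi/2$. Some subpath $\Gamma$ therefore joins two opposite half-axes at $z$ within the closed half-plane between them. Since \eqref{eq:coords} is symmetric, we may assume that this half-plane is $\{y_2\ge z_2\}$.

The point $z$ lies on a wall, and one endpoint of this wall is in $\{y_2\ge z_2\}$. Let $X$ be a rule in $\{y_2\ge\beta\}$. As $I$ is closed, every site $x\notin I$ is joined by a wall to a site in $x+X$. Thus $W(I)$ contains an unbounded path from $z$ that stays in $\{y_2\ge z_2\}$. This path has to meet $\Gamma$, which contradicts $\Gamma\subseteq\Omega$.
\end{proof}

Put $\kappa:=\beta/(10\ell)\le1/10$ and $R^+:=(1+\kappa)R$. We say that a cell $\Omega$ \emph{covers} a point $y$ if it contains a point $y'$ with $y_1'\ge y_1$ and $y_2'\ge y_2$.

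\begin{lemma}[Filling rectangles]\label{lem:fill}
The following holds for all large $R$. Let $I$ be closed, and let $\Omega$ be a cell of $I$ that contains $Q_R$. Then $\Omega$ contains the four segments from $0$ to $\pm R^+e_i$. Further, if $\Omega$ covers $y\in(0,R^+]^2$, then $(0,y_1)\times(0,y_2)\subseteq\Omega$.
\end{lemma}

\begin{proof}
All sites of $Q_R$ belong to $I$. Let $X$ be a rule in $\{y_1\le-\beta\}$, and consider the triangle
\[
T:=\big\{x:x_1>R,\ (\ell/\beta)(x_1-R)+|x_2|\le R-\ell\big\}.
\]
If $x\in T$, then $x+X\subseteq T\cup Q_R$, and the sites of $x+X$ lie at least $\beta$ to the left of $x$. By induction from left to right, all sites of $T$ belong to $I$. Since $\kappa\ell/\beta=1/10$, for large $R$ the set $T\cup Q_R$ contains all points within distance $\ell$ of the segment from $0$ to $R^+e_1$. So this segment avoids $W(I)$, and lies in $\Omega$. The other three segments are treated in the same way.

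Now let $z\in(0,y_1)\times(0,y_2)$. The points $0$, $R^+e_1$, $R^+e_2$ and a point of $\Omega$ that covers $y$ lie in the four different open quadrants around $z$. By Lemma \ref{lem:quadrants}, the rectangle avoids $W(I)$. It is connected and meets $Q_R$, hence it lies in $\Omega$.
\end{proof}

The next lemma is the only place where Definition \ref{def:planar} enters.

\begin{lemma}[Influence stays in a cell]\label{lem:influence}
Let $\CU$ be planar, and let $S'\subseteq S$ be sets of sites. Suppose that $x\in[S]\setminus[S']$ is at distance more than $\ell$ from $S\setminus S'$. Then some cell of $[S]$ comes within distance $\ell$ of both $x$ and $S\setminus S'$.
\end{lemma}

\begin{proof}
Run the dynamics from $S$, and put $x_0:=x$. Given $x_i\in[S]\setminus[S']$ with $x_i\notin S$, there is a rule $X_i$ such that $x_i+X_i$ is empty strictly before $x_i$ is. This set is not contained in $[S']$, because $[S']$ is closed. Choose $x_{i+1}\in(x_i+X_i)\setminus[S']$. The emptying times decrease, so the sequence stops at some $x_m\in S\setminus S'$, and $m\ge2$ by assumption.

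Let $i\le m-2$. The sets $\{x_i\}\cup(x_i+X_i)$ and $x_{i+1}+X_{i+1}$ are contained in $[S]$, so they contain no endpoint of a wall of $[S]$. By Definition \ref{def:planar}, no wall meets $(x_i,x_{i+1}]$. The union of these segments is connected, so $x_1$ and $x_{m-1}$ lie in the same cell.
\end{proof}

We close the section with our main example.

\begin{proof}[Proof of Corollary \ref{cor:fb} subject to Theorems \ref{thm:disc}--\ref{thm:length} and Corollary \ref{cor:kcm}]
Here we can take $w=e_1$, so that $\LL=\Z^2$. A bi-infinite occupied path with steps $(1,2)$ and $(2,1)$ is never emptied. By comparison with oriented site percolation, $q_c>0$, so that $\FB_L$ is a jamming family.

It suffices to check planarity for $X^\uparrow$, which is the set of sites in $K:=[-L,L]\times(0,L]$. Let $b\in X^\uparrow$, and let a bond $[u,v]$ meet $(0,b]$ in a point $p\in K$. Suppose that (i) fails, so that $u,v\notin K$, and $p$ is an interior point of the bond. Each endpoint violates at least one of the four inequalities that define $K$. The endpoints cannot violate the same inequality, as $p\in K$. They cannot violate opposite ones either, as $|u-v|\le L$. After a reflection in the vertical axis and a relabeling, we may thus assume that
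\[
v_1>L,\qquad 0<v_2\le L,\qquad u_1\le L,\qquad u_2\notin(0,L].
\]
Then $u_1\ge v_1-L>0$, and hence $0<u_1<p_1\le b_1<v_1$.

If $u_2>L$, then $v_2<p_2\le b_2<u_2$. If $u_2\le0$, then the linear function $y_2-y_1b_2/b_1$ is negative at $u$ and zero at $p$, so it is positive at $v$. This gives $u_2<b_2<v_1b_2/b_1<v_2$. In both cases $b$ is in the interior of the axis-parallel rectangle with opposite corners $u$ and $v$. So $u$ and $v$ are within distance $L$ of $b$ and lie in opposite open quadrants around it, which gives (ii).
\end{proof}

\section{Escapes and growing holes}\label{s:escape}
In this section we do not assume planarity. For integers $r\ge\ell$ and $M\ge12$, and $z\in\Z^2$, let $\Omega_r^M(z)$ be the cell that contains $z$ of the closed set
\begin{equation}\label{eq:forced}
\big[Q_r(z)\cup(A\cap Q_{Mr}(z))\big].
\end{equation}
This cell contains $Q_{r-\ell}(z)$. It is increasing in $A$, and depends only on the sites in $Q_{Mr}(z)\setminus Q_r(z)$. We define the \emph{escape event} and its probability by
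\[
\Esc_r^M(z):=\big\{\Omega_r^M(z)\not\subseteq Q_{10r}(z)\big\},\qquad
\pi_q^M(r):=\Pv_q\big(\Esc_r^M(0)\big).
\]

\begin{definition}[Confinement]
We call $q\in(0,1)$ \emph{confining} if $\lim_{r\to\infty}\pi_q^M(r)=0$ for every $M\ge12$.
\end{definition}

Our aim is to prove the following proposition. The strict inequality $q'<q$ is essential.

\begin{proposition}[Escapes empty the lattice]\label{prop:escape}
If $q\in(0,1)$ is not confining, then there is a $q'<q$ such that $\theta_n(q')\le C\e^{-c\sqrt n}$ for all $n$.
\end{proposition}

Put $\gamma:=1+\kappa/2$. Let $F_R$ be the event that every closed set $I\supseteq A\cap Q_{2R}$ with $Q_R\cap W(I)=\varnothing$ also satisfies $Q_{\gamma R}\cap W(I)=\varnothing$. This event is increasing and depends only on the sites in $Q_{2R}$. We write $F_R(z)$ for its translate by $z\in\Z^2$.

\begin{lemma}[Large holes grow]\label{lem:grow}
If $q\in(0,1)$ is not confining, then there are $q'\in(0,q)$, $c>0$ and $R_*\ge\ell$ such that $\Pv_{q'}(F_R)\ge1-\e^{-cR}$ for all real $R\ge R_*$.
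\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:escape} subject to Lemma \ref{lem:grow}]
We work under $\Pv_{q'}$. Put $t_j:=\gamma^jR_*$, let $n$ be large, and put $m:=\lceil\sqrt n\rceil$. For $z\in5m\Z^2\cap Q_n$, let $E(z)$ be the event that all sites in $Q_{2R_*}(z)$ belong to $A$, and that $F_{t_j}(z)$ holds whenever $t_j\le m$. These events are independent, and there are between $cn$ and $Cn$ of them. By the Harris inequality and Lemma \ref{lem:grow}, their probability is bounded below uniformly in $n$. Hence, outside an event of probability at most
\[
\e^{-cn}+Cn\sum_{j:\,t_j>m}\e^{-ct_j}\le C\e^{-c\sqrt n},
\]
there is a $z\in Q_n$ such that $Q_{2R_*}(z)$ is initially empty and $F_{t_j}(z)$ holds for all $j\ge0$.

Take $I:=[A\cap Q_{5n}]$. Then $Q_{t_0}(z)$ avoids $W(I)$, and we can apply $F_{t_j}(z)$ to $I$ as long as $t_j\le2n$. It follows that $Q_{2n}(z)$ avoids $W(I)$. This square contains the origin, so $0\in I$. Since $Q_{5n}\subseteq B_{Cn}$, the proposition follows.
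\end{proof}

In the rest of the section we prove Lemma \ref{lem:grow}. By Lemma \ref{lem:fill}, a large hole always advances along the axes, so the task is to move its corners. We fix $q$ and $M$ with $\limsup_r\pi_q^M(r)>0$, and put $M':=M+10$. We first turn an escape in an unknown direction into a step along the diagonal.

\begin{claim}[Diagonal jumps]\label{cl:jump}
For every $r\ge\ell$ there are events $G_r(y)$, $y\in\Z^2$, which are translates of each other and have the following properties.
\begin{enumerate}
\item[(a)] $G_r(y)$ depends only on the sites in $Q_{M'r}(y)$, and $\Pv_q(G_r(y))\ge(\pi_q^M(r)/80)^2$.
\item[(b)] Let $R$, $I$ and $\Omega$ be as in Lemma \ref{lem:fill}, with $I\supseteq A\cap Q_{2R}$. If $Q_{M'r}(y)\subseteq(0,R^+)^2$, the cell $\Omega$ covers $y$, and $G_r(y)$ holds, then $\Omega$ covers $y+(r,r)$.
\end{enumerate}
\end{claim}

\begin{proof}
On $\Esc_r^M(z)$, the cell $\Omega_r^M(z)$ meets the boundary of $Q_{10r}(z)$, which consists of $80$ segments of length $r$. By rotation invariance, there is a $j\in\{-10,\dots,9\}$ such that the two increasing events
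\begin{align*}
N(z)&:=\big\{\Omega_r^M(z)\text{ meets }z+[jr,(j+1)r]\times\{10r\}\big\},\\
N'(z)&:=\big\{\Omega_r^M(z)\text{ meets }z+\{10r\}\times[-(j+1)r,-jr]\big\}
\end{align*}
each have probability at least $\pi_q^M(r)/80$.

Suppose that $\Omega$ covers a point $x\in\Z^2\cap(3r,R^+]^2$, and that $z:=x-(2r,2r)$ satisfies $Q_{Mr}(z)\subseteq Q_{2R}$. By Lemma \ref{lem:fill}, $Q_r(z)\subseteq\Omega$. The set \eqref{eq:forced} is then contained in $I$, and so $\Omega_r^M(z)\subseteq\Omega$. Consequently,
\begin{equation}\label{eq:two-moves}
\Omega\text{ covers }x+r(j-2,\,8)\text{ on }N(z),\qquad
\Omega\text{ covers }x+r(8,\,-j-3)\text{ on }N'(z).
\end{equation}
With $z:=y-(2r,2r)$, we define
\[
G_r(y):=\begin{cases}
N(z)&\text{if }j\ge3,\\
N'(z)&\text{if }j\le-4,\\
N(z)\cap N'\big(z+r(j-2,8)\big)&\text{if }-3\le j\le2.
\end{cases}
\]
All centers involved are within distance $10r$ of $y$, so (a) follows from the Harris inequality. For (b), we apply \eqref{eq:two-moves} with $x=y$, and in the third case once more with $x=y+r(j-2,8)$. This is allowed because $Q_{M'r}(y)\subseteq(0,R^+)^2$. The total displacement is $r(j-2,8)$, $r(8,-j-3)$ and $r(j+6,5-j)$, respectively. In each case both coordinates are at least $r$.
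\end{proof}

From now on the events $G_r(y)$ are fixed, also when we vary $q$. We combine jumps of different sizes into routes. Write $s(y):=y_2-y_1$.

\begin{definition}[Routes]
An \emph{$n$-route} from $y\in\Z^2$ is a finite sequence of moves, starting at $y$, of the following three kinds:
\begin{itemize}
\item a \emph{shift} $x\to x-e_1$;
\item a \emph{drop} $x\to x-(1,1)$;
\item a \emph{jump} $x\to x+(r,r)$, which is allowed if $G_r(x)$ holds and $Q_{M'r}(x)$ lies in the open strip $\{s(y)<s<s(y)+n\}$.
\end{itemize}
We require that there are exactly $n$ shifts, and that the \emph{height} $x_2-y_2$ stays in $[0,10n]$. We write $H_n(y)$ for the largest final height of an $n$-route from $y$, and $H_n:=H_n(0)$.
\end{definition}

Shifts increase $s$ by one and keep the height, while drops and jumps keep $s$. An optimal route thus ends at $y+(H_n(y)-n,H_n(y))$. The route, and the squares used by its jumps, lie in $Q_{11n}(y)$. Given $y^0\in\Z^2$, we concatenate optimal routes by setting
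\begin{equation}\label{eq:walk}
y^{i+1}:=y^i+\big(H_n(y^i)-n,\ H_n(y^i)\big).
\end{equation}
Since $s(y^i)=s(y^0)+in$, the successive steps examine disjoint deterministic strips. By translation invariance, the variables $H_n(y^i)$ are i.i.d.\ copies of $H_n$.

The next claim is where the scales add up.

\begin{claim}[Steep routes]\label{cl:steep}
There is an $n$ such that $\Ev_q[H_n]>3n$.
\end{claim}

\begin{proof}
By Claim \ref{cl:jump}(a), there is an $\eta>0$ such that $\Pv_q(G_r(0))\ge\eta$ for infinitely many $r$. Suppose that $\lambda:=\sup_n\Ev_q[H_n]/n$ is at most $3$. Put $\ve:=\eta/(10M')$, and fix $n$ such that $\mu:=\Ev_q[H_n]/n\ge\lambda-\ve$. We let $r\to\infty$ along the above sequence. Let $k$ be the smallest integer with $kn>2M'r$, and put
\[
m:=2kn=4M'r+O(1),\qquad t:=\big\lfloor\max(\mu-\ve,0)\,kn\big\rfloor,\qquad x:=(t-kn,t).
\]
Let $E$ be the event that, from each of the three starting points $0$, $x$ and $x+(r,r)$, the first $k$ steps of \eqref{eq:walk} gain height at least $t$. By the law of large numbers, $\Pv_q(E)\to1$.

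On $E$, we build an $m$-route from the origin as follows. We follow $k$ steps of \eqref{eq:walk} and then drop to $x$. We jump to $x+(r,r)$ if $G_r(x)$ holds, and otherwise stay at $x$. We finish with $k$ further steps of \eqref{eq:walk}. The jump is allowed, since $s(x)=m/2$ and $s$ differs from $s(x)$ by at most $2M'r<m/2$ on $Q_{M'r}(x)$. The height stays between $0$ and $t+r+10kn\le14kn\le10m$. Therefore $H_m\ge\mathbf 1_E\,(2t+r\mathbf 1_{G_r(x)})$. The point $x$ is deterministic, so
\[
\frac{\Ev_q[H_m]}{m}\ge\frac{2t+\eta r-(2t+r)\Pv_q(E^c)}{m}
\ge\lambda-2\ve+\frac{\eta}{4M'}-o(1).
\]
For large $r$ the right-hand side exceeds $\lambda$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:grow}]
Take $n$ from Claim \ref{cl:steep}. The variable $H_n$ depends on finitely many sites, so its mean is continuous in the parameter. We can thus fix $q'\in(0,q)$ such that $\mu:=\Ev_{q'}[H_n]/n\in(3,10]$. Under $\Pv_{q'}$, the mean step of \eqref{eq:walk} is $u:=n(\mu-1,\mu)$.

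Let $R$ be large, put $k:=\lfloor R/(4\mu n)\rfloor$, and let $y^0\in\Z^2$ be a point closest to
\[
(1+3\kappa/4)(R,R)-ku.
\]
Up to a bounded error, both coordinates of $ku$ lie between $R/6$ and $R/4$. As $\kappa\le1/10$, this gives $y^0\in(R/2,R)^2$. By Hoeffding's inequality and a union bound, with probability at least $1-\e^{-cR}$,
\begin{equation}\label{eq:straight}
|y^i-y^0-iu|\le\kappa R/10\qquad\text{for all }i\le k.
\end{equation}
On this event, all squares $Q_{11n}(y^i)$ with $i\le k$ lie in $(0,R^+)^2$, and both coordinates of $y^k$ exceed $\gamma R$.

Assume \eqref{eq:straight}. Let $I\supseteq A\cap Q_{2R}$ be closed with $Q_R\cap W(I)=\varnothing$, and let $\Omega$ be the cell that contains $Q_R$. Then $\Omega$ covers $y^0$. Being covered is preserved by shifts and drops, which increase no coordinate. By Claim \ref{cl:jump}(b), it is also preserved by the jumps in our routes. Hence $\Omega$ covers $y^k$, and Lemma \ref{lem:fill} yields $(0,\gamma R]^2\subseteq\Omega$.

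The three rotated versions of \eqref{eq:straight} take care of the other quadrants, and Lemma \ref{lem:fill} takes care of the axes. Thus $\Pv_{q'}(F_R)\ge1-4\e^{-cR}$, and the lemma follows after decreasing $c$.
\end{proof}

\section{Boxing and locality}\label{s:boxing}
In this section we study confining values of $q$. We begin with a consequence of confinement that does not need planarity.

\begin{claim}[Cells are small]\label{cl:small}
Let $q$ be confining and $\ve\in(0,1)$. The probability that some cell of $[A\cap Q_n]$ meets $Q_n$ and has diameter at least $\ve n$ tends to zero as $n\to\infty$.
\end{claim}

\begin{proof}
Put $r:=\lfloor\ve n/30\rfloor$ and $M:=\lceil100/\ve\rceil$, and let $n$ be large. A cell as in the claim meets $Q_{r/2}(z)$ for some $z\in r\Z^2\cap Q_{n+r}$. Since $Q_n\subseteq Q_{Mr}(z)$, it is contained in $\Omega_r^M(z)$. Its diameter exceeds $20r$, so $\Esc_r^M(z)$ holds. The number of choices for $z$ is bounded, and $\pi_q^M(r)\to0$.
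\end{proof}

Let $R\ge4\ell$ be an integer and $z\in R\Z^2$. We say that a cell \emph{crosses at $z$} if it meets both $Q_R(z)$ and the boundary of $Q_{2R}(z)$. For a set of sites $S$, we call $z$ \emph{$S$-bad} (at scale $R$) if some cell of $[S\cap Q_{6R}(z)]$ crosses at $z$, and \emph{$S$-good} otherwise. Being bad is increasing in $S$. The cells of the empty set have diameter at most $2\ell$, since the bonds contain a square grid. So $z$ is $S$-good whenever $S\cap Q_{6R}(z)=\varnothing$. We write
\[
p_q(R):=\Pv_q(0\text{ is }A\text{-bad at scale }R),\qquad R_k:=1000^k.
\]

\begin{proposition}[Bad boxes are rare]\label{prop:rare}
Let $\CU$ be planar and $q$ confining. Then $p_q(R_k)=O(R_k^{-a})$ as $k\to\infty$, for every $a>0$.
\end{proposition}

The proposition follows from a recursion between consecutive scales.

\begin{lemma}\label{lem:recursion}
Let $\CU$ be planar. There is a $C$ such that for all $q$ and all $R\ge4\ell$,
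\[
p_q(1000R)\le C\,p_q(R)\,\big(p_q(R)+\pi_q^{12}(40R)\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rare} subject to Lemma \ref{lem:recursion}]
Claim \ref{cl:small} with $n=6R$ and $\ve=1/6$ gives $p_q(R)\to0$, and $\pi_q^{12}(40R)\to0$ by assumption. So for every $a>0$ we have $p_q(R_{k+1})\le1000^{-a}p_q(R_k)$ for all large $k$.
\end{proof}

To prove Lemma \ref{lem:recursion}, we compare $[S]$ with its local approximation
\[
\loc(S):=\big\{x\in\LL:x\in[S\cap Q_{3R}(x)]\big\},
\]
which is increasing in $S$ and satisfies $S\subseteq\loc(S)\subseteq[S]$.

\begin{claim}[Locality]\label{cl:local}
Let $\CU$ be planar, let $S$ be a set of sites, and let $z\in R\Z^2$.
\begin{enumerate}
\item[(a)] If $z$ is $S$-good, $x\in Q_{R/2}(z)$, and $x+X\subseteq\loc(S)$ for a rule $X$, then $x\in\loc(S)$.
\item[(b)] If all points of $R\Z^2$ are $S$-good, then $[S]=\loc(S)$.
\item[(c)] If $[S]$ and $\loc(S)$ agree on $Q_{3R}(z)$, and a cell of $[S]$ crosses at $z$, then $z$ is $S$-bad.
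\end{enumerate}
\end{claim}

\begin{proof}
Put $S_z:=S\cap Q_{6R}(z)$, and note that $\loc(S)\cap Q_{3R}(z)\subseteq[S_z]$.

In (a), we get $x+X\subseteq[S_z]$, and hence $x\in[S_z]$. Suppose that $x\notin[S\cap Q_{3R}(x)]$. By Lemma \ref{lem:influence}, some cell of $[S_z]$ comes within distance $\ell$ of $x$ and of the complement of $Q_{3R}(x)$. This cell crosses at $z$, a contradiction.

In (b), the set $\loc(S)$ is closed by (a), and it contains $S$.

In (c), there is a path in $Q_{2R}(z)$ from $Q_R(z)$ to the boundary that avoids $W([S])$. The sets $[S]$ and $[S_z]$ agree on $Q_{3R}(z)$, so this path also avoids $W([S_z])$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:recursion}]
Put $S:=A\cap Q_{6000R}$ and $r:=40R$. Suppose that the origin is bad at scale $1000R$. Then $[S]$ has a cell $\Omega$ of diameter at least $1000R$. In the remainder, good and bad refer to scale $R$. We show that one of the following holds:
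\begin{enumerate}
\item[(1)] there are two $S$-bad points at distance more than $12R$;
\item[(2)] there is an $S$-bad point $z_0$ for which $\Esc_r^{12}(z_0)$ holds.
\end{enumerate}
This proves the lemma. Indeed, only boundedly many points can be $S$-bad, and $S$-bad points are $A$-bad. Further, for given points, the two events in (1) depend on disjoint sets of sites, and so do the two events in (2).

The cell $\Omega$ crosses at every point of $R\Z^2$ within distance $R/2$ of one of its points. By Claim \ref{cl:local}(b) and (c), there is an $S$-bad point $z_0$. Suppose that both (1) and (2) fail. Then all $S$-bad points lie in $Q_{12R}(z_0)$, and $\Omega_r^{12}(z_0)\subseteq Q_{10r}(z_0)$. We compare the two configurations in which the surroundings of $z_0$ are fully occupied and fully empty:
\[
S^-:=\big(S\cap Q_{12r}(z_0)\big)\setminus Q_{20R}(z_0),\qquad
S^+:=S^-\cup Q_{20R}(z_0).
\]
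Every point is $S^-$-good, because it is either $S$-good, or its box of radius $6R$ misses $S^-$. By Claim \ref{cl:local}(b), $[S^-]\subseteq\loc(S)$. Any cell of $[S^+]$ that comes within distance $\ell$ of $Q_{20R}(z_0)$ is contained in $\Omega_r^{12}(z_0)$, and hence in $Q_{10r}(z_0)$. Lemma \ref{lem:influence} therefore gives
\begin{equation}\label{eq:contained}
[S^+]\setminus\loc(S)\subseteq[S^+]\setminus[S^-]\subseteq Q_{10r+\ell}(z_0).
\end{equation}

We claim that $J:=\loc(S)\cup[S^+]$ is closed. Let $x+X\subseteq J$ for a rule $X$. If $x\notin Q_{11r}(z_0)$, then $x+X\subseteq\loc(S)$ by \eqref{eq:contained}. A point of $R\Z^2$ closest to $x$ is $S$-good, so $x\in\loc(S)$ by Claim \ref{cl:local}(a). If $x\in Q_{11r}(z_0)$, then $S\cap Q_{3R}(y)\subseteq S^+$ for every $y\in x+X$. Hence $x+X\subseteq[S^+]$, and $x\in[S^+]$.

It follows that $[S]\subseteq J$. By \eqref{eq:contained}, the sets $[S]$ and $\loc(S)$ agree outside $Q_{11r}(z_0)$. The diameter of $\Omega$ exceeds $24r$, so $\Omega$ contains a point outside $Q_{12r}(z_0)$. Take $z\in R\Z^2$ within distance $R/2$ of this point. Then $\Omega$ crosses at $z$, and $Q_{3R}(z)$ is disjoint from $Q_{11r}(z_0)$. By Claim \ref{cl:local}(c), $z$ is $S$-bad. This is a contradiction, since $z\notin Q_{12R}(z_0)$.
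\end{proof}

\section{`Critical' proofs}\label{s:critical}
We now have all the ingredients for Theorems \ref{thm:disc} and \ref{thm:general}. The starting point is that, for every jamming family,
\begin{equation}\label{eq:qc-confining}
q_c\text{ is confining.}
\end{equation}
Indeed, otherwise Proposition \ref{prop:escape} would give $\theta(q')=0$ for some $q'<q_c$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Every cell of $[A\cap B_n]$ is contained in a cell of $[A\cap Q_{Cn}]$. The first statement thus follows from \eqref{eq:qc-confining} and Claim \ref{cl:small}. If $B_{\ve n}\subseteq[A\cap B_n]$ and $n$ is large, then a single cell contains $B_{\ve n/2}$, which gives the second statement.
\end{proof}

By \eqref{eq:qc-confining}, Theorem \ref{thm:disc} is a special case of the next lemma.

\begin{lemma}\label{lem:positive}
Let $\CU$ be planar and $q$ confining. Then $\theta(q)>0$, and $\theta_n(q)-\theta(q)=O(n^{-a})$ for every $a>0$.
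\end{lemma}

\begin{proof}
Put $S_j:=A\cap Q_{6R_j}$. For large $k$, let $D_k$ be the event that for every $j\ge k$, all points of $R_j\Z^2$ are $S_{j+1}$-good at scale $R_j$. For each $j$ only boundedly many points can be bad, so by Proposition \ref{prop:rare},
\begin{equation}\label{eq:Dk}
\Pv_q(D_k^c)\le C\sum_{j\ge k}p_q(R_j)=O(R_k^{-a})\qquad\text{for every }a>0.
\end{equation}
On $D_k$, Claim \ref{cl:local}(b) gives $[S_{j+1}]\cap Q_{3R_j}\subseteq[S_j]$ for all $j\ge k$. Every site of $[A]$ belongs to some $[S_j]$, so by downward induction
\begin{equation}\label{eq:stabilize}
[A]\cap Q_{3R_k}\subseteq[S_k]\qquad\text{on }D_k.
\end{equation}
On $D_k$ the origin is also good at scale $R_k$. So $Q_{2R_k}$ meets a wall of $[S_k]$, and some site of $Q_{3R_k}$ lies outside $[S_k]$. By \eqref{eq:stabilize}, this site is never emptied. Since $\Pv_q(D_k)>0$ for large $k$, translation invariance gives $\theta(q)>0$.

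For the second statement, take the largest $k$ with $Q_{6R_k}\subseteq B_n$. Then $R_k\ge cn$, and \eqref{eq:stabilize} shows that $\theta_n(q)-\theta(q)\le\Pv_q(D_k^c)$. We conclude by \eqref{eq:Dk}.
\end{proof}

\section{`Off-critical' proofs}\label{s:off}
In this section $\CU$ is a planar jamming family and $q>q_c$. We use the following result of Hartarsky, which holds for all update families with $q_c<1$.

\begin{theorem}[{\cite[Theorems 3.5 and 3.7]{Har21}}]\label{thm:hartarsky}
Let $\tilde q_c:=\inf\{q:\sum_nn\theta_n(q)<\infty\}$. If $q\in(\tilde q_c,1)$, then $\theta_n(q)\le\e^{-cn}$ for some $c>0$ and all $n$, and $\gap(q)>0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $q\in(q_c,1)$. Then $\theta(q)=0$, so $q$ is not confining by Lemma \ref{lem:positive}. Proposition \ref{prop:escape} gives a $q'<q$ with $\sum_nn\theta_n(q')<\infty$. Hence $q>\tilde q_c$, and Theorem \ref{thm:hartarsky} applies.
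\end{proof}

For the remaining two proofs we let $q\downarrow q_c$. Put $\delta:=q-q_c$, and let $R$ be the largest of the scales $R_k$ with $R_k\le\delta^{-1/3}$. The box $Q_{6R}$ has at most $C\delta^{-2/3}$ sites. Comparing the two product measures, every event $E$ that depends only on these sites satisfies
\begin{equation}\label{eq:tilt}
\Pv_q(E)\le(q/q_c)^{C\delta^{-2/3}}\,\Pv_{q_c}(E)=(1+o(1))\,\Pv_{q_c}(E).
\end{equation}
Together with \eqref{eq:qc-confining} and Proposition \ref{prop:rare}, this gives
\begin{equation}\label{eq:near}
p_q(R)=O(\delta^b)\ \text{ for every }b>0,\qquad
\Pv_q\big(0\in[A\cap Q_{6R}]\big)\le1-\theta(q_c)+o(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Let $n:=\delta^{-a}$ and $S:=A\cap B_n$. At most $Cn^2$ points of $R\Z^2$ can be $S$-bad. If none of them is, then by Claim \ref{cl:local}(b), $0\in[S]$ implies $0\in[A\cap Q_{6R}]$. Hence, by \eqref{eq:near},
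\[
1-\theta_n(q)\le\Pv_q\big(0\in[A\cap Q_{6R}]\big)+Cn^2p_q(R)\le1-\theta(q_c)+o(1).
\]
In the other direction, $\theta_n(q)\le\theta_n(q_c)\to\theta(q_c)$. Since $\theta(q_c)>0$ and $\theta_n$ is non-increasing in $n$, we also obtain $\Xi(q)>\delta^{-a}$ for all small $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kcm}]
We have shown that every $q\in(q_c,1)$ exceeds $\tilde q_c$, so the gap is positive by Theorem \ref{thm:hartarsky}.

For the upper bound, put $S:=A\cap Q_{6R}$ and take $f:=\mathbf 1_{\{0\in[S]\}}$ in \eqref{eq:gap}. We have $\Pv_q(f=1)\ge q_c$. By \eqref{eq:near} and Theorem \ref{thm:disc}, $\Var(f)$ therefore stays bounded away from zero as $\delta\to0$.

Sites outside $Q_{6R}$ do not contribute to the numerator of \eqref{eq:gap}. Neither do sites $x\in Q_{5R}$, since for these $\chi_x=1$ implies $x\in[S\setminus\{x\}]$. For the remaining sites,
\[
\Ev_q[\Var_x(f)]=(1-q)\,\Pv_q\big(x\in A,\ 0\in[S]\setminus[S\setminus\{x\}]\big).
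\]
On the event on the right, Lemma \ref{lem:influence} provides a cell of $[S]$ that comes within distance $\ell$ of both $0$ and $x$. As $|x|>5R$, the origin is then bad at scale $R$. We conclude that $\gap(q)\le CR^2p_q(R)$, and \eqref{eq:near} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB99} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.}, 99:419--453, 1999.

\bibitem{BBPS16} P.~Balister, B.~Bollob\'as, M.~Przykucki, and P.~Smith. Subcritical $\CU$-bootstrap percolation models have non-trivial phase transitions. \emph{Trans. Amer. Math. Soc.}, 368:7385--7411, 2016.

\bibitem{BG90} C.~Bezuidenhout and G.~Grimmett. The critical contact process dies out. \emph{Ann. Probab.}, 18:1462--1482, 1990.

\bibitem{BSU15} B.~Bollob\'as, P.~Smith, and A.~Uzzell. Monotone cellular automata in a random environment. \emph{Combin. Probab. Comput.}, 24:687--722, 2015.

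\bibitem{CMRT08} N.~Cancrini, F.~Martinelli, C.~Roberto, and C.~Toninelli. Kinetically constrained spin models. \emph{Probab. Theory Related Fields}, 140:459--504, 2008.

\bibitem{CLR79} J.~Chalupa, P.~L. Leath, and G.~R. Reich. Bootstrap percolation on a Bethe lattice. \emph{J. Phys. C}, 12:L31--L35, 1979.

\bibitem{DTT18} H.~Duminil-Copin, V.~Tassion, and A.~Teixeira. The box-crossing property for critical two-dimensional oriented percolation. \emph{Probab. Theory Related Fields}, 171:685--708, 2018.

\bibitem{Dur84} R.~Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.}, 12:999--1040, 1984.

\bibitem{Ent87} A.~C.~D. van Enter. Proof of Straley's argument for bootstrap percolation. \emph{J. Stat. Phys.}, 48:943--945, 1987.

\bibitem{FS83} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.}, 88:151--184, 1983.

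\bibitem{Har21} I.~Hartarsky. $\CU$-bootstrap percolation: critical probability, exponential decay and applications. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57:1255--1280, 2021. arXiv:1806.11405.

\bibitem{JS07} M.~Jeng and J.~M. Schwarz. Comment on ``Jamming percolation and glass transitions in lattice models''. \emph{Phys. Rev. Lett.}, 98:129601, 2007.

\bibitem{JS08} M.~Jeng and J.~M. Schwarz. On the study of jamming percolation. \emph{J. Stat. Phys.}, 131:575--595, 2008.

\bibitem{JS10} M.~Jeng and J.~M. Schwarz. Force-balance percolation. \emph{Phys. Rev. E}, 81:011134, 2010. arXiv:0806.1552.

\bibitem{Sch92} R.~H. Schonmann. On the behavior of some cellular automata related to bootstrap percolation. \emph{Ann. Probab.}, 20:174--193, 1992.

\bibitem{SLC06} J.~M. Schwarz, A.~J. Liu, and L.~Q. Chayes. The onset of jamming as the sudden emergence of an infinite $k$-core cluster. \emph{Europhys. Lett.}, 73:560--566, 2006.

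\bibitem{TB08} C.~Toninelli and G.~Biroli. A new class of cellular automata with a discontinuous glass transition. \emph{J. Stat. Phys.}, 130:83--112, 2008. arXiv:0709.0378.

\bibitem{TBF06} C.~Toninelli, G.~Biroli, and D.~S. Fisher. Jamming percolation and glass transitions in lattice models. \emph{Phys. Rev. Lett.}, 96:035702, 2006.

\end{thebibliography}

\end{document}
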